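\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\tr{\operatorname{tr}}
\newcommand\I{\sqrt{-1}}
\newcommand\eps{\varepsilon}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cN{\mathcal{N}}
\newcommand\Ca{\mathbf{C}_\alpha}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Optimal concentration of eigenvalue counts]{Random matrices: Optimal concentration of eigenvalue counts for general means and variances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
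Let $M_n$ be a Hermitian matrix with independent entries having arbitrary means, variances bounded below, and bounded fourth central moments. We show that the number of eigenvalues in an interval $I$ differs from its deterministic prediction $\mu(I)$ by $T$ or more with probability
$O(\exp(-c\min(T^2/\log(2+\mu(I)/T),\,T\log(2+T))))$.
For subgaussian entries the second term of the minimum can be deleted. The bound is independent of the dimension, holds for all $I$ and $T$, and is optimal for this class up to the constants. The proof exposes the rows of the matrix in an adaptive order.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the number $N_I$ of eigenvalues of a random Hermitian matrix $M_n$ in an interval $I$. We seek one tail bound for $N_I$ that covers all intervals and all sizes of deviation. We begin with the model.

\begin{definition}[Wigner-type matrices]\label{model}
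Let $K\ge1$. A \emph{Wigner-type matrix} is an $n\times n$ matrix $M_n=A+(\xi_{ij})$, where $A$ is deterministic and Hermitian, $\xi_{ji}=\overline{\xi_{ij}}$, and the $\xi_{ij}$ with $i\le j$ are independent with mean zero. We require
$$\E|\xi_{ij}|^4\le K\quad\text{for all }i,j,\qquad s_{ij}:=\E|\xi_{ij}|^2\ge 1/K\quad\text{for }i\ne j,$$
and we let the $s_{ii}$ be any numbers in $[1/K,K]$. For $0<\alpha\le2$, the matrix \emph{obeys Condition $\Ca$} if also $\P(|\xi_{ij}|\ge t)\le2\exp(-(t/K)^\alpha)$ for all $i,j$ and $t>0$.
\end{definition}

No bound is imposed on $A$. The entries may be real or complex, their laws may depend on $n$, and their real and imaginary parts may be dependent. We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$, and $X\asymp Y$ if $X\ll Y\ll X$. The constants $C,c>0$ depend only on $K$ and $\alpha$.

The prediction for $N_I$ comes from the Dyson equation. For $J\subset[n]:=\{1,\dots,n\}$, let $S_J[X]$ be the diagonal matrix whose $j$th entry is $\sum_{l\in J}s_{jl}X_{ll}$ for $j\in J$ and zero otherwise. For $\Im z>0$, the equation $G=(A-z-S_{[n]}[G])^{-1}$ has a unique solution with $\Im G>0$ \cite{HRS}, and
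$$\tr G(z)=\int\frac{d\mu(x)}{x-z}$$
for a positive measure $\mu$ of mass $n$. For a \emph{Wigner matrix}, where $A=0$ and $s_{ij}=1$, this is the semicircle law: $\mu(I)=\frac n{2\pi}\int_{I/\sqrt n}(4-x^2)_+^{1/2}\,dx$.

Our starting point is the following result. Under a moment assumption, it reduced the deviation scale $\log^{O(\log\log n)}n$ of Erd\H os, Yau and Yin \cite{EYY} to $\log^{O(1)}n$.

\begin{theorem}[Tao and Vu \cite{TV}]\label{old}
Let $M_n$ be a Wigner matrix that obeys Condition $\Ca$ for some $\alpha$ and matches the Gaussian Unitary Ensemble (GUE) to third order off the diagonal. Then $\P(|N_I-\mu(I)|\ge T)\ll n^{O(1)}\exp(-cT^c)$ for all $I$ and $T>0$.
\end{theorem}

Much more is now known for Wigner matrices. Cacciapuoti, Maltsev and Schlein \cite{CMS} reached the scale $T\asymp\log n$. G\"otze, Naumov, Tikhomirov and Timushev \cite{GNTT,GNT} obtained polylogarithmic scales with $4+\delta$ and then four moments. Bourgade, Lopatto and Zeitouni \cite{BLZ} proved a Gaussian tail, with the sharp constant, for bulk eigenvalues under Condition $\Ca$ in the range $T=O(\log n)$. For the variance of $N_I$ in the GUE and under moment matching, see \cite{Gus,DV}.

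For general means and variances, the local laws of \cite{AEK,EKS,EHR} give $|N_I-\mu(I)|\le n^\eps$ with high probability. They assume that all moments are finite, that $\|A\|\ll\sqrt n$, and that the normalized solution of the Dyson equation is bounded; \cite{EHR} also allows correlations. See \cite{CEH} for more general deformations of Wigner matrices, and \cite{LLS} for a central limit theorem in the bulk.

Our main result is the following.

\begin{theorem}[Main theorem]\label{main}
Let $M_n$ be a Wigner-type matrix. For every interval $I$ and every $T>0$,
\begin{equation}\label{bound}
\P(|N_I-\mu(I)|\ge T)\ll\exp\left(-c\min\left(\frac{T^2}{\log(2+\mu(I)/T)},\ T\psi(T)\right)\right),
\end{equation}
where $\psi(T):=\log(2+T)$. Under Condition $\Ca$ the same holds with $\psi(T):=T^{\alpha/2}$.
\end{theorem}

In particular, Theorem \ref{old} holds with $\exp(-cT)$ in place of $\exp(-cT^c)$, with no matching hypothesis and only four moments. For $\alpha=2$ the right side of \eqref{bound} becomes $\exp(-cT^2/\log(2+\mu(I)/T))$, which covers everything from typical fluctuations to events of probability $e^{-cn^2}$. The endpoints of $I$ may lie in the bulk, at an edge or cusp, or outside the support of $\mu$. Neither term of the minimum can be improved:

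\begin{proposition}[Optimality]\label{sharp}
Let $k$ be large and $\sqrt{\log k}\le T\le ck$. For each choice of $\psi$ in Theorem \ref{main}, there are a matrix obeying the corresponding hypotheses, with $K$ depending at most on $\alpha$, and an interval with $\mu(I)\le k$, such that
$$\P(|N_I-\mu(I)|\ge T)\gg\exp\left(-C\min\left(T^2/\log(2+k/T),\ T\psi(T)\right)\right).$$
\end{proposition}

Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $M_n$. By \eqref{basic} below, $|\tr G|\ll\sqrt n$, so $\mu$ has no atoms. For real $0<t<n$ choose $\gamma_t$ with $\mu((-\infty,\gamma_t])=t$. Set $\gamma_t=-\infty$ for $t\le0$ and $\gamma_t=+\infty$ for $t\ge n$.

\begin{corollary}[Variance and rigidity]
Let $M_n$ be a Wigner-type matrix with $n\ge2$.
\begin{itemize}
\item[(i)] $\E|N_I-\mu(I)|^2\ll\log(2+\mu(I))$ for every interval $I$.
\item[(ii)] For $D\ge1$, $\sup_I|N_I-\mu(I)|\ll D\log n$ with probability $1-O(n^{-D})$.
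\item[(iii)] $\P(\lambda_i\notin[\gamma_{i-T},\gamma_{i+T}])$ obeys the bound \eqref{bound}, with $\min(i,n+1-i)$ in place of $\mu(I)$.
\end{itemize}
\end{corollary}

\begin{proof}
For (i), integrate \eqref{bound}. For (ii), take a union bound over the intervals $(-\infty,\gamma_j]$, $1\le j<n$, and use monotonicity. For (iii), apply \eqref{bound} to $(-\infty,\gamma_{i\pm T}]$ or to its complement.
\end{proof}

\begin{remark}
We do not determine the best constant $c$, so the sharp constant of \cite{BLZ} is not recovered. Proposition \ref{sharp} concerns the whole class, and a particular ensemble may obey a better bound. Some lower bound on the variances is needed, as diagonal matrices show.
\end{remark}

We prove Theorem \ref{main} in Sections \ref{reduce}--\ref{cancel} and Proposition \ref{sharp} in Section \ref{lower}. We reveal the rows of $M_n$ one at a time, and after each step we solve the Dyson equation for the part that is still random. The resulting prediction for $N_I$ is almost a martingale, with bounded increments. The spectral parameter is regularized only on a set of rows that are revealed last. This keeps the equation stable throughout, without any classification of the singularities of $\mu$.

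Row martingales are classical in this subject \cite{BS}. Following a self-consistent equation along a random evolution is the idea of the method of characteristics \cite{HL,vSW,EHR}. The use of positivity in the stability analysis goes back to \cite{AEK}. We choose the next row by averaging a potential, in the spirit of \cite{BSS}.

We write $\|X\|$ for the operator norm and $\|X\|_q$ for the Schatten norms, $X_{JJ}$ for a principal submatrix, and $1_J$ for a coordinate projection. Vectors are identified with diagonal matrices where convenient.

\section{Reduction to a phase function}\label{reduce}

A \emph{state} is a pair $(J,B)$, with $J\subset[n]$ and $B$ Hermitian. \emph{Exposing} the row $i\in J$ replaces it with
\begin{equation}\label{expose}
J':=J\setminus\{i\},\qquad B':=B+xe_i^*+e_ix^*+\xi_{ii}e_ie_i^*,\qquad x:=\sum_{j\in J'}\xi_{ji}e_j.
\end{equation}
Exposing all rows leads from the initial state $([n],A)$ to the final state $(\emptyset,M_n)$. If each $i$ is chosen using only the past and independent randomness, the unexposed entries keep their original joint law.

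Given a state and a diagonal matrix $z$ with $\Im z>0$, let $G=G(z)$ be the solution of
\begin{equation}\label{dyson}
G=(B-z-S_J[G])^{-1},\qquad\Im G>0.
\end{equation}
By \cite[Theorem 2.1]{HRS} it exists, is unique, and is the limit of the fixed point iteration. It is therefore holomorphic in $z$. Taking imaginary parts gives
\begin{equation}\label{ward}
\Im G=GvG^*=G^*vG,\qquad v:=\Im z+S_J[\Im G],
\end{equation}
and in particular $|G_{jj}|\le1/\Im z_j$. Define the \emph{phase}
$$\Phi(z):=\Im\left(\log\det G-\tfrac12\tr(GS_J[G])\right),$$
where $\log\det G$ is the sum of the principal logarithms of the eigenvalues. Differentiating with the help of \eqref{dyson}, we find
\begin{equation}\label{dphi}
d\Phi=\Im\tr(G\,dz).
\end{equation}

Let $\eta\ge0$ be diagonal. On the upper half-plane, $w\mapsto\tr\eta G(z+w\eta)$ has nonnegative imaginary part and modulus at most $\operatorname{rank}(\eta)/\Im w$. It is thus the Stieltjes transform of a positive measure $\nu$ of mass at most $\operatorname{rank}\eta$, and
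\begin{equation}\label{arctan}
\Phi(z+\I s\eta)-\Phi(z)=\int\arctan(s/x)\,d\nu(x)\qquad(s>0).
\end{equation}

\begin{lemma}[Interlacing]\label{interlace}
If two triples $(J,B,z)$ agree after deletion of one index $i$, their phases differ by at most $\pi$.
\end{lemma}

\begin{proof}
By \eqref{arctan}, adding $\I s$ to $z_i$ changes the phase by at most $\pi/2$. As $s\to\infty$, $G$ stays bounded, and so does $G^{-1}$ apart from its $(i,i)$ entry $-\I s+O(1)$. Hence $G_{ii}\to0$, and every limit point of the complementary minor of $G$ solves \eqref{dyson} for the deleted triple. By uniqueness, the phase tends to $\pi/2$ plus the phase of that triple.
\end{proof}

From now on $\tau$ is larger than a sufficiently large constant, and $0<\eta_0\le1$. Given $J_*\subset[n]$ and a real $E$, set
$$b:=\sqrt\tau,\qquad\eta:=b1_{J_*},\qquad z_E:=E+\I(\eta_0+\eta),$$
$$\Psi(E):=\Phi(E+\I\eta_0),\qquad f(E):=\tr\eta G(z_E).$$
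By \eqref{dphi}, $\Psi$ is increasing. Since $|\arctan(1/x)-\frac x{1+x^2}|\le\frac2{1+x^2}$, formula \eqref{arctan} gives
\begin{equation}\label{smooth}
|\Psi(E)-\Phi(z_E)+\Re f(E)|\le2\Im f(E).
\end{equation}
Cauchy's formula and \eqref{dphi} give
\begin{equation}\label{circle}
f(E)=\frac{2\I}\pi\int_0^{2\pi}\Phi\left(z_E+\tfrac12e^{\I t}\eta\right)e^{-\I t}\,dt.
\end{equation}
We mark the initial and final states by subscripts, and put $\cN(E):=\Psi_{\rm fin}(E)-\Psi_{\rm in}(E)$. This random variable does not depend on $J_*$ or on the order of exposure.

\begin{theorem}[Concentration of the phase]\label{phase}
Let $E_1<E_2$, let $k\ge\tau+\Psi_{\rm in}(E_2)-\Psi_{\rm in}(E_1)$, and set $L:=\log(2+k/\tau)$. For $a=1,2$, suppose that $\Im f_{\rm in}(E_a)\le2\tau$, and that $\Im f_{\rm in}(E_a)\ge3\tau/4$ unless $J_*=[n]$. Then $\cN(E_2)-\cN(E_1)=O(\tau)$ outside an event of probability
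\begin{equation}\label{fail}
O\left(\exp(-c\min(\tau^2/L,\tau\psi(\tau)))\right).
\end{equation}
In the \emph{separated case}, where $|\Im f_{\rm in}(E_1)-\Im f_{\rm in}(E_2)|\ge\tau/4$, each $\cN(E_a)$ is $O(\tau)$ outside such an event.
\end{theorem}

We first deduce Theorem \ref{main}. By approximation, we may assume that $I=(E,E')$ is bounded and that its endpoints are almost surely not eigenvalues. Take $k:=\tau+\Psi_{\rm in}(E')-\Psi_{\rm in}(E)$.

Starting from the empty set, enlarge $J_*$ one index at a time until $\Im f_{\rm in}(E)\ge\tau$ or $J_*=[n]$. By Lemma \ref{interlace} and \eqref{circle}, we then have $\Im f_{\rm in}(E)\le\tau+4\pi$. If $|\Im f_{\rm in}(E')-\Im f_{\rm in}(E)|\le\tau/4$, Theorem \ref{phase} applies to $E,E'$. Otherwise the difference equals $\tau/4$ at some intermediate energy, and the separated case gives $\cN(E)=O(\tau)$. In that event we repeat the construction, starting from $E'$. In all cases $\cN(E')-\cN(E)=O(\tau)$ outside an event of probability \eqref{fail}.

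By \eqref{dphi} and the limit $z\to\I\infty$, we have $\Psi_{\rm in}(E)=\int\arg(x-E-\I\eta_0)^{-1}d\mu(x)$. The same formula holds for $\Psi_{\rm fin}$, with the counting measure of the eigenvalues. So as $\eta_0\to0$,
$$\cN(E')-\cN(E)\to\pi(N_I-\mu(I)),\qquad k\to\tau+\pi\mu(I).$$
Fatou's lemma now gives \eqref{bound}, with $\tau$ a small multiple of $T$. The claim is trivial for bounded $T$.

It remains to prove Theorem \ref{phase}. We may assume $L\le\tau^2$, since otherwise there is nothing to prove.

\section{Stability of the Dyson equation}

For a solution of \eqref{dyson}, write $F:=G_{JJ}$, $g_j:=G_{jj}$, $y_j:=\Im g_j$, and
$$V:=\sum_{j\in J}y_j,\quad V_*:=\sum_{j\in J_*}y_j,\quad W:=V+b,\quad d:=\sum_{j\in J}|g_j|^2,\quad\theta:=\|F\|_4^2+\frac b{W^2}.$$
Set $p_j(X):=\|Xe_j\|^2+\|X^*e_j\|^2$ and $p_j:=p_j(F)$. If $v\ge v_0$ on $J$, then \eqref{ward} shows that $\Im F$ dominates both $v_0FF^*$ and $v_0F^*F$. One can always take $v_0=V/K$. Therefore
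\begin{equation}\label{basic}
\|F\|\le1/v_0,\qquad p_j\le2y_j/v_0,\qquad\|F\|_4^2\le\|\Im F\|_2/v_0,\qquad\|F\|_2\ll1.
\end{equation}

We only use states with $J\supset J_*$ or $J\subset J_*$. Call $z$ \emph{admissible} if $z=z_E+w\eta$ with $|w|\le1/2$, if $V_*\le9b$, and if either $V_*\ge b/6$ or $J_*=[n]$. In this case $v\asymp W$ on $J$, so
\begin{equation}\label{adm}
\|F\|+\theta\ll1/W,\qquad|g_j|^2\le p_j\ll y_j/W\ll W^{-2}\quad(j\in J).
\end{equation}

\begin{lemma}[Stability]\label{stab}
Let $X,X'$ be $J\times J$ matrices with $\Im X,\Im X'\ge0$. Let $u,y'$ be positive vectors with $\max u\ll\min u$, and put $u':=S_J[y']$. Suppose that $S_J[XuX^*]\le(1-\kappa)u$ for some $\kappa\ge0$, and that $(X'^*u'X')_{jj}\le y'_j$ for all $j$. Then for every diagonal $\delta$,
$$\|\delta-S_J[X\delta X']\|\gg(\kappa+\|\Im X\|_2^2)\|\delta\|.$$
\end{lemma}

\begin{proof}
The entries of $u'$ are comparable to each other, and the hypotheses give $\|X\|_2,\|X'\|_2\ll1$. Let $m$ maximize $|\delta_m|/\sqrt{u_mu'_m}$, and rescale so that $\delta_m=u_m=u'_m=1$. Let $r$ be the left side of the claim; we may assume $r\le1$. The diagonal matrix $H:=\delta/u'$ satisfies $|H|^2u'\le u$. Expanding the square gives
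$$\sum_{j,l}s_{mj}u'_l\,|X_{jl}H_l-\overline{X'_{lj}}|^2\le(1-\kappa)+S_J[X'^*u'X']_m-2(1-r).$$
Hence $\kappa\le2r$ and $\|XH-X'^*\|_2^2\ll r$. Also the $m$th entry of $u'-S_J[X'^*u'X']$ is at most $2r$. This vector is the image under $S_J$ of a nonnegative vector, so all its entries are $O(r)$. It follows that
$$\delta=S_J[XHu'X']+O(r)=S_J[X'^*u'X']+O(\sqrt r)=u'+O(\sqrt r).$$
Thus $H=1+O(\sqrt r)$ and $\|X-X'^*\|_2^2\ll r$. Finally, $\|X-X'^*\|_2\ge\|\Im X+\Im X'\|_2\ge\|\Im X\|_2$.
\end{proof}

By \eqref{ward}, the hypothesis on $X'$ holds, with $y'=y$, for the block $F$ of any solution and for its principal submatrices. The hypothesis on $X$ holds for $F$ with $u=S_J[y]$ and $\kappa=0$. Admissibility gives more.

\begin{corollary}\label{stab2}
Let $z$ be admissible, and let $J'$ be $J$ with at most one index removed. Let $X,X'$ be $J'\times J'$ matrices, with $X'$ as in Lemma \ref{stab}, $\Im X\ge0$, and $\|X-F_{J'J'}\|_1\ll1/W$. Then
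$$\|\delta\|\ll(b\theta)^{-1}\|\delta-S_{J'}[X\delta X']\|.$$
\end{corollary}

\begin{proof}
We claim that $F$ satisfies the hypothesis on $X$ in Lemma \ref{stab} with $\kappa\gg\tau/W^2$. If $J\subset J_*$, take $u=v$, since $S_J[FvF^*]\le v-\Im z\le(1-c)v$ on $J$. Otherwise take $u=S_J[y]$. For $j\in J$,
$$y_j=(FuF^*)_{jj}+(G(\Im z)G^*)_{jj}=(F^*uF)_{jj}+(G^*(\Im z)G)_{jj}.$$
Let $Q$ and $Q'$ be the sums over $j\in J$ of the two terms containing $\Im z$. Multiplying by $u_j$ and summing shows that $Q\asymp Q'$. Summing the second expression over $J_*$, where $\Im z\ge b/2$, gives $b\ll VQ/b+Q'$. So $Q\gg\tau/W$. The first expression gives $S_J[FuF^*]\le u-Q/K$, and the claim follows.

Replacing $F$ by $X$ decreases $\kappa$ by $O(W^{-2})$ and $\|\Im F\|_2$ by $O(1/W)$. As $\tau$ is large, \eqref{basic} shows that the factor in Lemma \ref{stab} is $\gg\tau/W^2+W^2\|F\|_4^4\gg b\theta$.
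\end{proof}

Next we compare different spectral parameters. Quantities evaluated at $z_{E_a}$ carry the label $a$. Call a state \emph{good} if:
\begin{itemize}
\item $\Im f(E_a)\le3\tau$, and $\Im f(E_a)\ge\tau/2$ unless $J_*=[n]$, for $a=1,2$;
\item $\Psi(E_2)-\Psi(E_1)\le100k$;
\item in the separated case, $|\Im f(E_1)-\Im f(E_2)|>\tau/10$.
\end{itemize}
Set $b':=k/b\ge b$ and $h(W):=\min(1,b'/W)^{1/2}$.

\begin{lemma}\label{close}
Consider a good state with $J\ne\emptyset$.
\begin{itemize}
\item[(i)] Every $z=z_{E_a}+w\eta$ with $|w|\le1/2$ is admissible, and satisfies $y_j\asymp y_j^a$, $|g_j|\ll|g_j^a|$ and $\|F-F^a\|_2\ll b/W_a$.
\item[(ii)] At least one of the following holds, and in the separated case {\rm(B)} holds:
\begin{itemize}
\item[(A)] $|W_1-W_2|\le b/10$ and $\|F^1-F^2\|_2\ll(b/W_1)^{1/2}$;
\item[(B)] $\|\Im F^a\|_2\ll h(W_a)$ for $a=1,2$.
\end{itemize}
\end{itemize}
\end{lemma}

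\begin{proof}
Differentiating \eqref{dyson} in a diagonal direction $U\ge0$ and using \eqref{ward}, we obtain
\begin{equation}\label{deriv}
\dot F=(GUG)_{JJ}+F\delta F,\quad\delta=S_J[\dot F],\quad\|(GUG)_{JJ}\|_1\le\tr(U\Im G)/v_0.
\end{equation}

(i) Each $g_j$ maps the disc $|w|<1$ to the upper half-plane. The Schwarz lemma gives the bounds on $y_j$ and $g_j$. As $y_j$ changes by a factor of at most $3$, $z$ is admissible. The matrix $(G\eta G)_{JJ}$ has trace norm $O(\tau/W)$, and operator norm $O(\|\Im F\|)=O(1/W)$ by \eqref{ward}. Its Hilbert--Schmidt norm is thus $O(b/W)$. Corollary \ref{stab2} gives $\|F\delta F\|_2\le\theta\|\delta\|\ll b/W$. Now integrate.

(ii) Suppose that, say, $H:=\|\Im F^1\|_2>C_1h(W_1)$ for a large constant $C_1$. Since $H\ll1$, we have $W_1\gg C_1^2b'$, and so $J\supset J_*$. Let $F$ be the block at $z_E$, and move $E$ from $E_1$ towards $E_2$ for as long as $\|F-F^1\|_1\le b/10$.

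In this range $V\asymp W_1$. Hence $\|F\|\ll1/W_1$, $\|F-F^1\|_2\ll(b/W_1)^{1/2}$, and $\|\Im F\|_2\ge H/2$. Also $|f(E)-f(E_1)|\le\tau/10$, so \eqref{smooth} and the monotonicity of $\Psi$ give $|\Phi(z_E)-\Phi(z_{E_1})|\ll k$. By \eqref{deriv}, \eqref{dphi} and Lemma \ref{stab},
$$\|\partial_EF\|_1\ll\frac{\partial_E\Phi(z_E)}{W_1H^2},\qquad\text{so}\qquad\|F-F^1\|_1\ll\frac k{W_1H^2}\le\frac b{C_1^2}.$$
Thus $E$ reaches $E_2$, and (A) holds. We also get $|f(E_2)-f(E_1)|\le\tau/10$, which is impossible in the separated case.
\end{proof}

\section{Exposing a single row}

For a random variable $X$, define
$$[X]:=\sup_{2\le r\le\psi(\tau)}r^{-1/\alpha}\|X\|_{L^r},\qquad\iota:=0$$
under Condition $\Ca$. In the case of four moments, define $[X]:=\|X\|_{L^2}$ and $\iota:=1$.

Let $x$ be as in \eqref{expose}. Under Condition $\Ca$ we use the Hanson--Wright inequality in the form of \cite[Theorem 2.1]{Sam}: for deterministic $U$ and $r\ge2$,
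\begin{equation}\label{hw}
\|x^*Ux-\E x^*Ux\|_{L^r}\ll r^{1/2}\|U\|_2+r^{2/\alpha}\|U\|.
\end{equation}
(The complex case follows from the real one by decoupling the off-diagonal part \cite[Theorem 3.1.1]{PG}.) Taking $U$ of rank one gives $\|u^*x\|_{L^r}\ll r^{1/\alpha}\|u\|$. With only four moments, direct expansion gives \eqref{hw} for $r=2$, and $\|u^*x\|_{L^4}\ll\|u\|$. Since $\psi(\tau)^{1/\alpha}=b$ under Condition $\Ca$, in both cases
\begin{equation}\label{forms}
[u^*x]\ll\|u\|,\qquad[x^*Ux-\E x^*Ux]\ll\|U\|_2+b\|U\|.
\end{equation}

Let $\Sigma_{jl}:=1_{j\ne l}\E\xi_{jl}^2$. For a $J\times J$ matrix $X$, set
\begin{align*}
Z_i(X)&:=e_i^*Xx+x^*Xe_i-X_{ii}(x^*Xx-\E x^*Xx-\xi_{ii}),\\
D_i(X)&:=\tfrac12\sum_{j\in J}(X_{ij}^2\Sigma_{ji}+\Sigma_{ij}X_{ji}^2).
\end{align*}
Both are real when $X$ is Hermitian. A \emph{weight} for $z$ is a nonnegative family $(w_i)_{i\in J}$ with
$$\sum_iw_i\ll1,\qquad w_i\ll Wy_i/\tau.$$
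For admissible $z$ this implies $w_i\ll1/\tau$. Examples are $p_i$ and $y_i/W$.

\begin{proposition}[One row]\label{row}
Let $z$ be admissible for $(J,B)$. There is a weight $w$, with $w_i\ge p_i$, such that the following hold for every $i\in J$. Primes denote values after row $i$ is exposed, and expectations are over that row.
\begin{itemize}
\item[(i)] $[\Phi'-\Phi+\Im Z_i(F)]^2\ll(b/W)^{1/2}w_i+\iota|g_i|^2$.
\item[(ii)] $\E|\Phi'-\Phi|^3+|\E(\Phi'-\Phi)-\Im D_i(F)|\ll(b/W)^{1/2}w_i+|g_i|^2+dp_i$.
\item[(iii)] $W'=W-y_i+WX/\tau$ and $d'=d-|g_i|^2+\tilde X/W$, where $X,\tilde X=O(1)$ and $|\E X|+|\E\tilde X|+[X]^2+[\tilde X]^2\ll w_i$.
\item[(iv)] Let $\Delta:=F'-F$ and $\Delta_0:=-F(xe_i^*+e_ix^*)F$, both restricted to $J'\times J'$. Then $\|\Delta\|_2\ll1/W$, $\|\E\Delta\|_2\ll w_i/W$, and $\E\|\Delta-\Delta_0\|_2^2\ll|g_i|^2+w_i/W$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\sigma_j:=\operatorname{diag}(s_{jl})_{l\in J}$, and define
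$$w_i:=p_i+\theta^{-2}\Big(p_i^2+\sum_{j\in J}p_j\,p_i(F\sigma_jF)\Big).$$
Since $\sum_ip_i^2+\|F\sigma_jF\|_2^2\ll\theta^2$, the $w_i$ have sum $O(1)$. Since $\theta\ge b/W^2$, \eqref{adm} gives $w_i\ll p_iW^2/\tau$. So $w$ is a weight. Fix $i$, and write $g,p,w$ for $g_i,p_i,w_i$. Put $\sigma:=\sigma_i1_{J'}=\E xx^*$.

\emph{Step 1: keeping the diagonal of $G$ frozen.} Define
$$\tilde G:=(G^{-1}+g\sigma)^{-1},\qquad\hat G:=(B'-z-S_{J'}[G])^{-1},$$
and put $\tilde F:=\tilde G_{JJ}$, $\tilde g:=\tilde G_{ii}$, $\hat F:=\hat G_{J'J'}$ and $\hat\Delta:=\hat F-F_{J'J'}$. We have
\begin{equation}\label{tilde}
\tilde F=(1+gF\sigma)^{-1}F=F(1+g\sigma F)^{-1},\quad\|\tilde F-F\|_1\ll|g|,\quad\tilde g=g(1+O(p)).
\end{equation}
With $a:=\xi_{ii}+S_J[G]_i$, we have $\hat G^{-1}=\tilde G^{-1}+xe_i^*+e_ix^*+ae_ie_i^*$. Set
$$\ell_1:=e_i^*\tilde Fx,\quad\ell_2:=x^*\tilde Fe_i,\quad q:=x^*\tilde Fx-a,\quad R:=(1+\ell_1)(1+\ell_2)-\tilde gq.$$
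The formulas for a perturbation of rank two give $\det\hat G=R^{-1}\det\tilde G$ and
\begin{equation}\label{rank}
\hat G-\tilde G=R^{-1}\tilde G\left(qe_ie_i^*-(1+\ell_1)e_ix^*-(1+\ell_2)xe_i^*+\tilde gxx^*\right)\tilde G.
\end{equation}
The diagonal matrix $-\Im\hat G^{-1}$ is positive, and is $\gg W$ on $J'$. So $\|\hat F\|\ll1/W$. As \eqref{rank} has rank at most two, for every outcome we have
$$\eps:=\|\hat\Delta\|_1\ll1/W.$$

Note that $\E q=\tr\sigma(\tilde F-F)-s_{ii}g=O(|g|)$ and $[q]\ll1$. Let
$$\ell:=|\ell_1|+|\ell_2|,\quad\chi:=\ell+|\tilde gq|,\quad Z:=\ell_1+\ell_2-\tilde gq,\quad\cE:=\{\chi\le1/10\}.$$
Then $[\chi]\ll\sqrt p$ and $\P(\cE^c)\ll p$. On $\cE$ we have $R=1+Z+O(\chi^2)$. Since $\E Z=O(|g|^2)$, this gives $\E1_\cE(R^{-1}-1)=O(p)$.

\emph{Step 2: testing $\hat\Delta$.} For a matrix $\Gamma$ supported on $J'\times J'$, put $\tilde\Gamma:=\tilde F\Gamma\tilde F$ and
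$$N(\Gamma):=p_i(F\Gamma F)^{1/2}+\sqrt p\,\|F\Gamma F\|_2+p\|F\Gamma F\|_1.$$
By \eqref{tilde}, the same expression formed with $\tilde\Gamma$ is $O(N(\Gamma))$. Also
$$\tr\Gamma(\tilde F-F)=-g\tr\sigma\tilde\Gamma-g^2\tr(\sigma\tilde\Gamma\sigma F)=-\tilde g\tr\sigma\tilde\Gamma+O(\sqrt pN(\Gamma)).$$
So by \eqref{rank}, on $\cE$ the trace $\tr\Gamma\hat\Delta$ is the sum of $(R^{-1}-1)\tilde g\tr\sigma\tilde\Gamma$, an error $O(\sqrt pN(\Gamma))$, and the four centered variables
$$(q-\E q)\tilde\Gamma_{ii},\qquad-x^*\tilde\Gamma e_i,\qquad-e_i^*\tilde\Gamma x,\qquad\tilde g(x^*\tilde\Gamma x-\tr\sigma\tilde\Gamma),$$
each multiplied by a factor $1+O(\chi)$. We also have $1_\cE=1+O(\chi)$. By \eqref{forms} and Cauchy--Schwarz,
\begin{equation}\label{test}
\begin{gathered}
\|1_\cE\tr\Gamma\hat\Delta\|_{L^2}\ll N(\Gamma),\qquad|\E1_\cE\tr\Gamma\hat\Delta|\ll\sqrt pN(\Gamma),\\
{[1_\cE\tr\Gamma\hat\Delta]}\ll N(\Gamma)+\sqrt p\,\theta\|\Gamma\|.
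\end{gathered}
\end{equation}
In general $N(\Gamma)\ll\sqrt p\|\Gamma\|/W$, while $N(e_je_j^*)\ll\sqrt{p_j}(|F_{ij}|+|F_{ji}|)+\sqrt p\,p_j$. Hence
\begin{equation}\label{diag}
\|\E1_\cE\hat\Delta\|_1\ll\frac pW,\quad\sum_j\|1_\cE\hat\Delta_{jj}\|_{L^2}\ll\sqrt p,\quad\sum_j\E1_\cE|\hat\Delta_{jj}|^2\ll\frac p{W^2}.
\end{equation}

Let $Q:=\|Fx\|^2+\|F^*x\|^2$, so that $\E Q\ll1$ and $[Q-\E Q]\ll\theta$. On $\cE$, \eqref{rank} gives $\eps\ll\sqrt p(1+Q)+p|q|$. As $\eps\ll1$, it follows that $\eps^2\ll p+\sqrt p|Q-\E Q|+p|q|$. Thus $[1_\cE\eps]\ll\sqrt p$ and $[1_\cE\eps^2]\ll\theta\sqrt w$.

Put $\rho:=S_{J'}[\hat\Delta]$, and define $\zeta$ by
$$b\theta\zeta:=\Big(\sum_jp_j|\rho_j|^2\Big)^{1/2}+\eps^2.$$
Taking $\Gamma=\sigma_j1_{J'}$ in \eqref{test} gives $[1_\cE\rho_j]^2\ll p_i(F\sigma_jF)+p^2+p\theta^2\ll p/W^2$. By Minkowski's inequality and the bound $\|\rho\|\ll\eps$,
\begin{equation}\label{zeta}
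[1_\cE\zeta]\ll\sqrt w/b,\qquad\|\hat F\rho\|_2\ll b\theta\zeta\ll\zeta b/W.
\end{equation}

\emph{Step 3: restoring the equation.} Let $\delta:=S_{J'}[\Delta]$. Then $G'^{-1}=\hat G^{-1}-\delta$, so
\begin{equation}\label{delta}
F'=\hat F+\hat F\delta F',\qquad\delta-S_{J'}[\hat F\delta F']=\rho.
\end{equation}
By Corollary \ref{stab2}, for every outcome $\|\delta\|\ll1/(Wb\theta)\le W/\tau$. Hence $U:=\hat F\delta$ has norm at most $1/2$, and $F'=(1-U)^{-1}\hat F$. Since $\|\hat F\|_4^2\ll\theta$, we get
\begin{equation}\label{crude}
\|F'\|+\|\Delta\|_2\ll1/W,\qquad\|\Delta\|_1\ll W/\tau.
\end{equation}
The matrix $\delta-\rho$ solves the second equation in \eqref{delta} with right side $S_{J'}[\hat F\rho F']=O(b\theta\zeta)$. A second use of Corollary \ref{stab2} gives
\begin{equation}\label{fine}
\|\delta-\rho\|\ll\zeta,\qquad\|U\|_2\ll\zeta,\qquad\|U\|\ll\zeta b/W.
\end{equation}

Write $F$ for $F_{J'J'}$ in the rest of this step. By \eqref{fine}, $\|\hat F\delta F'-F\delta F\|_1\ll(\eps^2+\zeta^2)/W$. With $\bar\delta:=\E1_\cE\delta$, we deduce from \eqref{diag} that
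$$\|\E1_\cE\Delta-F\bar\delta F\|_1\ll w/W.$$
Apply $S_{J'}$ and then Corollary \ref{stab2}, to get $\|\bar\delta\|\ll w/(Wb\theta)$. Using \eqref{crude} on $\cE^c$, we conclude that
\begin{equation}\label{mean}
\|\E\Delta\|_2\ll w/W,\qquad\|\E\Delta\|_1\ll wW/\tau.
\end{equation}

\emph{Step 4: proof of {\rm(iii)} and {\rm(iv)}.} We have
$$X=\frac\tau W\Im\tr\Delta,\qquad\tilde X=W\sum_{j\in J'}\left(2\Re(\overline{g_j}\Delta_{jj})+|\Delta_{jj}|^2\right).$$
Both are $O(1)$ by \eqref{crude}, and hence $O(\chi)$ on $\cE^c$. On $\cE$ we have $|X|\ll b(|\tr\hat\Delta|+\zeta)$ and $|\tilde X|\ll\|\Delta\|_1\ll\eps+\zeta$. This bounds $[X]$ and $[\tilde X]$. The bounds on the means follow from \eqref{mean}, \eqref{diag}, \eqref{crude} and $\|F'-\hat F\|_2\ll\zeta/W$.

Only the last claim of (iv) remains. On $\cE$, by \eqref{tilde} and \eqref{rank},
$$\|\Delta-\Delta_0\|_2\ll|g|(1+Q)+p|q|+\chi\sqrt{pQ}+\zeta/W.$$
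On $\cE^c$ this norm is $O(1/W+\sqrt{pQ})$. The claim follows, since $\E\min(\chi,1)Q\ll\sqrt p\ll1/W$.

\emph{Step 5: the phase.} We pass from $G$ to $G'$ through $\tilde G$ and $\hat G$. The three increments of $\log\det$ are
$$-g\tr\sigma F+O(|g|^2),\qquad-\log R,\qquad\tfrac12\tr\delta(\hat F+F')+O(\|U\|\|U\|_2^2).$$
The last comes from comparing the power series of $-\tr\log(1-U)$ and $\frac12\tr(U+(1-U)^{-1}U)$. On $\cE$, $\log R$ is the principal value. Indeed, along the path $(tx,t^2a)$, $0\le t\le1$, the inverse matrix keeps a negative definite imaginary part and $R$ stays within $1/2$ of $1$. On the other hand,
$$\tfrac12\tr(G'S_{J'}[G'])-\tfrac12\tr(GS_J[G])=\tfrac12\tr\delta(F+F')-g\tr\sigma F-\tfrac12s_{ii}g^2.$$
By the symmetry of $S_{J'}$, together with \eqref{delta}, \eqref{zeta} and \eqref{fine},
$$\tr\delta\hat\Delta=\tr\rho\hat\Delta+\tr(UF'\rho)=\tr\rho\hat\Delta+O(\zeta^2b/W).$$
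So on $\cE$,
\begin{equation}\label{incr}
\Phi'-\Phi=-\Im\log R+O\left(|g|^2+|\tr\rho\hat\Delta|+\min(1,(b/W)^{2/3}\zeta^2)\right).
\end{equation}
Here we truncated the error $(\zeta^2+\zeta^3)b/W$ at $1$, as Lemma \ref{interlace} permits. We have $|\tr\rho\hat\Delta|\ll\eps^2\ll\zeta b/W$, and $\E1_\cE|\tr\rho\hat\Delta|\ll p/W$ by \eqref{diag}.

Using Lemma \ref{interlace} on $\cE^c$, we obtain for every outcome
$$|\Phi'-\Phi+\Im Z|\ll\min(\chi,\chi^2)+|g|^2+1_\cE(b/W)^{1/3}\zeta.$$
Under Condition $\Ca$, \eqref{hw} gives $[\chi^2]\ll bp\ll\sqrt p\,b/W$. With four moments, $\E\min(\chi,\chi^2)^2\ll\E\ell^4+\E|\tilde gq|^2\ll p^2+|g|^2$. Also $[Z-Z_i(F)]\ll bp$ by \eqref{tilde}. This proves (i). The same inequality and $|\Phi'-\Phi|\le\pi$ give the third moment bound in (ii), since $\E\ell^3\ll p/W$.

For the mean, note that on $\cE$
$$\log R=Z-\tfrac12(\ell_1^2+\ell_2^2)+\tilde gq(\ell_1+\ell_2)+O(\ell^3+|\tilde gq|^2).$$
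On $\cE^c$ we have $\ell^3+|\tilde gq|^2\gg1+\chi^2$, so this error dominates both $\Phi'-\Phi$ and the displayed terms. We may therefore take the expectation of those terms over all outcomes. We have $\frac12\E(\ell_1^2+\ell_2^2)=D_i(F)+O(p/W)$. By independence, only the diagonal of $\tilde F$ contributes to $\E q(\ell_1+\ell_2)$. Hence
$$|\tilde g\,\E q(\ell_1+\ell_2)|\ll|g|\sqrt p(\sqrt d+|g|)\ll|g|^2+dp.$$
With \eqref{incr}, this completes the proof of (ii).
\end{proof}

\section{The order of exposure, and a supermartingale}\label{mart}

We follow two kinds of functionals of the state. The \emph{control functionals} are
$$\Re f(E_a),\quad\Im f(E_a)\quad(a=1,2),\qquad\frac\tau k(\Phi(z_{E_2})-\Phi(z_{E_1})).$$
The \emph{target functionals} are $\Phi(z_{E_2})-\Phi(z_{E_1})$ and, in the separated case, each $\Phi(z_{E_a})$. We stop the exposure as soon as a control functional has moved by $\tau/100$ from its initial value. By \eqref{smooth}, every earlier state is good. By \eqref{smooth} again, it suffices to show that outside an event of probability \eqref{fail} we never stop, and each target moves in total by $O(\tau)$.

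The next row is always taken from $J^\circ$, defined as $J\setminus J_*$ if this set is nonempty and as $J$ otherwise. For admissible $z$, every weight obeys
\begin{equation}\label{weights}
\sum_{i\in J^\circ}w_i\ll\sum_{i\in J^\circ}y_i/W.
\end{equation}
Indeed, either $\sum_{J^\circ}y_i\ge b$ and the right side is $\gg1$, or $W\ll b$ and the bound holds term by term.

For $\alpha>1$ let $\alpha':=\alpha/(\alpha-1)$. Put $c_1:=\min(\frac12,\alpha'-2)$ if $1<\alpha<2$, and $c_1:=\frac12$ in all other cases. Define
$$\varphi(W):=(b/W)^{c_1}+h(W)/L,\qquad\Lambda(W):=\int_b^W\varphi(t)\frac{dt}t.$$
Then $\Lambda$ is concave. It is bounded, because $L=\log(2+b'/b)$.

By \eqref{circle}, each functional has the form $\cF=\int\Phi(z)\,dm(z)$, for a fixed signed measure $m$ of total variation $O(1)$. Set $D_i^\cF:=\int\Im D_i(F(z))\,dm(z)$. Lemma \ref{interlace} gives $\cF'-\cF=O(1)$.

\begin{lemma}\label{func}
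In a good state there are weights $w^a$ for $z_{E_a}$, with $w_i^a\ge y_i^a/W_a$, such that the following holds. Put
$$\kappa_i:=\sum_a\varphi(W_a)w_i^a,\qquad\kappa'_i:=\sum_a\left(|g_i^a|^2+d_ay_i^a/W_a\right).$$
When row $i$ is exposed, every functional obeys
\begin{gather*}
[\cF'-\cF]^2\ll\min\Big(L\kappa_i+\iota\kappa'_i,\ \kappa_i+\sum_ay_i^a/W_a\Big),\\
\E|\cF'-\cF|^3+|\E(\cF'-\cF)-D_i^\cF|\ll\kappa_i+\kappa'_i.
\end{gather*}
Moreover, $|D_i^\cF|\ll\kappa_i$ for control functionals, and $|D_i^\cF|\ll\sum_ah(W_a)w_i^a\le L\kappa_i$ for targets. In case {\rm(B)}, $|\Im D_i(F^a)|\ll h(W_a)w_i^a$.
\end{lemma}

\begin{proof}
Integrate Proposition \ref{row}(i),(ii) against $m$. By Lemma \ref{close}(i), the average over a circle of the weights so obtained is a weight for its center. It remains to bound the integrals of $\Im Z_i$ and $\Im D_i$. The trivial estimate $[Z_i(F)]^2\ll p_i$ gives the second term of the minimum.

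Suppose that $X,X'$ have Hilbert--Schmidt norm $O(1)$ and operator norm $O(1/W)$, and that $\|X-X'\|_2\ll\beta$ with $b/W\le\beta\le1$. Put $\tilde w_i:=p_i(X)+p_i(X')+\beta^{-2}p_i(X-X')$. By \eqref{forms} and Cauchy--Schwarz,
$$[Z_i(X)-Z_i(X')]^2\ll\beta^2\tilde w_i,\qquad|D_i(X)-D_i(X')|\ll\beta\tilde w_i.$$
For $\Re f$ and $\Im f$ the measure $m$ has mass zero, and we compare $F(z)$ with $F^a$, using $\beta=b/W_a$. For the other functionals we use Lemma \ref{close}(ii). In case (A) we compare $F^1$ with $F^2$, using $\beta=(b/W_1)^{1/2}$. In case (B) we compare $F^a$ with its Hermitian part, using $\beta=h(W_a)$.

Each $\tilde w$ that arises is a weight for $z_{E_a}$, or in case (A) a sum of weights for the two energies. We add these to $w^1,w^2$. For the last control functional we also use $\tau L/k\ll1$.
\end{proof}

\begin{lemma}\label{mgf}
Let $X=O(1)$ be real, with $v:=[X]^2\ll1/\tau$. Let $0<\lambda\le c_0\psi(\tau)$, with $c_0$ small. Then
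$$\log\E e^{\lambda X}\le\lambda\E X+O(\lambda^2v+\lambda\mathcal R).$$
Here $\mathcal R=\tau^{1/4}\E|X|^3$ in the case of four moments, $\mathcal R=c_0(\tau v)^{\alpha'/2}$ if $1<\alpha<2$, and $\mathcal R=0$ otherwise.
\end{lemma}

\begin{proof}
With four moments, use Taylor's theorem and $\lambda^2e^{O(\lambda)}\ll\tau^{1/4}$. Under Condition $\Ca$, put $t:=\lambda\sqrt v$. For $2\le r\le\psi(\tau)$ we have $\lambda^r\E|X|^r/r!\le(Ctr^{1/\alpha-1})^r$. The later terms decrease geometrically, since $X=O(1)$.

If $\alpha\le1$, then $tr^{1/\alpha-1}\ll c_0$ in this range, and the terms sum to $O(t^2)$. If $\alpha>1$, they sum to $O(t^2\exp(O(t^{\alpha'})))$. As $|\lambda\E X|\ll t$, this gives $\log\E e^{\lambda X}\le\lambda\E X+O(t^2+t^{\alpha'})$. That suffices for $\alpha=2$. For $\alpha<2$, note that $\lambda^{\alpha'-1}\le c_0\tau^{\alpha'/2}$.
\end{proof}

For a small constant $\eps_0$, define the potential and its gain by
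$$\Pi:=\sum_a\left(\eps_0\tau\Lambda(W_a)+bd_a\right),\qquad H_i:=\sum_a\left(\eps_0\tau\varphi(W_a)\frac{y_i^a}{W_a}+b|g_i^a|^2\right).$$
We fix $\eps_0$ so that $0\le\Pi\le\tau/200$, and $H_i\le1/100$ in good states. By concavity and Proposition \ref{row}(iii),
$$\Pi'-\Pi\le-H_i+\sum_a\left(\eps_0\varphi(W_a)X_a+(b/W_a)\tilde X_a\right).$$
The last sum is $O(1)$. Its mean, third absolute moment and squared norm $[\cdot]^2$ are $O(\kappa_i)$.

Set $\lambda:=c_0\min(\tau/L,\psi(\tau))$. We apply Lemma \ref{mgf} to this sum plus $\pm(\cF'-\cF)$. For $1<\alpha<2$ we have $(\tau v)^{\alpha'/2}\ll\tau\kappa_i$, because $\tau\kappa_i\ll1$ and $\tau y_i^a/W_a\ll(b/W_a)^2$. Lemma \ref{func} therefore gives
\begin{equation}\label{step}
\log\E e^{\lambda(\pm(\cF'-\cF)+\Pi'-\Pi)}\le\lambda(\pm D_i^\cF+Q_i-H_i),
\end{equation}
where
$$Q_i:=C\left((c_0\tau+\tau^{1/4})\kappa_i+\tau^{1/4}\kappa'_i\right)$$
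and $C$ is independent of $c_0$. Enlarging $C$, we have $|D_i^\cF|\le Q_i$ for the control functionals, and also for the targets if $L\le c_0\tau$.

By \eqref{adm}, $d_a\le\sum_{J^\circ}|g_j^a|^2+O(b/W_a)$. Together with \eqref{weights}, this shows that for $c_0$ small and then $\tau$ large,
\begin{equation}\label{budget}
\sum_{i\in J^\circ}Q_i\le\frac1{10}\sum_{i\in J^\circ}H_i,\qquad Q_i\le\frac1{100}.
\end{equation}

\emph{Case 1: $L\le c_0\tau$.} At each step expose the first $i\in J^\circ$ with $2Q_i\le H_i$. By \eqref{step}, $\exp(\lambda(\pm(\cF-\cF_{\rm in})+\Pi))$ is a supermartingale for every functional, up to our stopping time. By the maximal inequality, the probability that any functional moves by $\tau/100$ is $O(e^{-\lambda\tau/200})$. This proves Theorem \ref{phase} in this case.

\emph{Case 2: $L>c_0\tau$.} Now $\lambda\le1$. Choose $i$ uniformly from $J^\circ$, and let a bar denote the average over $i$. By \eqref{budget} and the inequality $e^t\le1+t+t^2$ for $|t|\le1$, the same expressions are supermartingales for the control functionals.

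For a target we subtract $\overline{D^\cF}$ from each increment. Since $|D_i^\cF|\ll\min(1/\tau,L\kappa_i)$, we have $\lambda|D_i^\cF|^2\le Q_i$. Hence the average of $\exp(\lambda(\pm(D_i^\cF-\overline{D^\cF})+Q_i-H_i))$ is at most $1$ as well. So outside an event of probability $O(e^{-\lambda\tau/200})$ we never stop, and each target moves by $\sum\overline{D^\cF}+O(\tau)$, where the sum is over all steps.

As $\tau^2/L\ll\tau$ in this case, Theorem \ref{phase} follows from the next proposition.

\begin{proposition}\label{drift}
In Case 2, each target satisfies $\sum\overline{D^\cF}=O(\tau)$ with probability $1-O(e^{-c\tau})$. The sum is over the steps up to the stopping time.
\end{proposition}

\section{Cancellation in the drift}\label{cancel}

Taking absolute values would only bound the drift by $O(L)$, so we must find cancellation. Recall that $\tau\ll L\le\tau^2$. We index the steps by $s$, and write $m:=|J^\circ|$. Expectations of increments are conditional on the past, and include the choice of $i$.

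Fix one energy, drop its label, and set $\varpi:=\bar y/W$ and $\bar D:=\overline{D_i(F)}$. Then $|\bar D|\ll\varpi$. By Proposition \ref{row}(iii) and \eqref{weights},
\begin{equation}\label{decay}
\E W'\le W(1-\varpi/2).
\end{equation}
So for any stopping time $s_0$, the maximal inequality shows that with probability at least $1-e^{-\tau}$,
\begin{equation}\label{clock}
\log W(s)+\frac12\sum_{s_0\le r<s}\varpi(r)\le\log W(s_0)+\tau\qquad\text{for all }s\ge s_0.
\end{equation}

\begin{lemma}\label{single}
Let $s_0$ be a stopping time such that $\log W(s_0)\ll L$ whenever the process is still running at $s_0$. Then $\sum_{s\ge s_0}\Im\bar D(s)=O(\tau)$ with probability $1-O(e^{-c\tau})$.
\end{lemma}

\begin{proof}
Condition on the past at $s_0$. Then $\vartheta(s):=\sum_{s_0\le r<s}1/m(r)$ is deterministic. By \eqref{clock}, the steps from the first time that $W\le e^\tau$ onwards contribute $O(\tau)$. Before that time $J\supsetneq J_*$ and $\varpi\asymp1/m$, so \eqref{clock} gives $\vartheta\le CL$. The steps before that time with $\vartheta\le\tau$ contribute $O(\tau)$.

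We may thus restrict to the window of steps at which $\tau<\vartheta\le CL$, the process is running, and $W$ has not yet fallen to $e^\tau$. While $W>e^\tau$, Proposition \ref{row}(iii) gives $\E d'\le(1-1/m)d+O(be^{-\tau}/m)$. With $\omega^2:=d+b/W$, iteration yields
\begin{equation}\label{omega}
\E\,\omega(s)^2\,1_{s\text{ in the window}}\ll be^{-\tau}.
\end{equation}

Let $\circ$ be the entrywise product, and $\|\cdot\|_{\ell^1}$ the entrywise $\ell^1$ norm. Restrict $\Sigma$ to $J\times J$, and put
$$Y:=F\circ F,\qquad t_l:=\tr(\Sigma Y)^l.$$
Since $\sum_{J_*}p_i\ll b/W$, we have $\bar D=(t_1+O(b/W))/m$. So it suffices to bound the sum of $\Im t_1/m$ over the window.

By \eqref{ward}, the vector $u_j:=\sum_{l\in J}s_{jl}y_l$ obeys $|\Sigma||Y|u\le u$, with absolute values taken entrywise. So the powers of $\Sigma Y$ are uniformly bounded on $\ell^\infty(J)$. The same holds for $\Sigma Y'$, with $Y'$ extended by zero. In particular the eigenvalues $\beta_j$ of $\Sigma Y$ lie in the closed unit disc.

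We have $|(\Sigma Y)_{jl}|\ll p_l$. This gives $t_1=O(1)$. After conjugation by $\operatorname{diag}(\sqrt{p_j})$, Schur's inequality also gives $\sum|\beta_j|^2\ll1$. The partial sums of $\sum_l\sin(l\phi)/l$ are uniformly bounded, so Abel summation gives $\sum_{l=2}^N\Im\beta_j^l/l=O(|\beta_j|^2)$. Hence, in every state and for every $N$,
\begin{equation}\label{sine}
\sum_{l\le N}\frac{\Im t_l}l=O(1).
\end{equation}

Next we compute the evolution of $t_l$ in the window. Let $Y^{(i)}$ consist of row and column $i$ of $Y$. Then
$$Y'-Y=-Y^{(i)}+2F\circ\Delta+\Delta\circ\Delta.$$
We have $\E\|\Delta_0\|_1^2\ll1/m$. Proposition \ref{row}(iv) gives
\begin{equation}\label{Y}
\E\|Y'-Y-2F\circ\Delta_0\|_{\ell^1}^2\ll\omega^2/m,\qquad\E\|Y'-Y\|_{\ell^1}^2\ll1/m.
\end{equation}
For fixed $i$ and $j,l\in J'$,
$$\E(\Delta_0)_{jl}^2=(Y\Sigma)_{ji}Y_{il}+Y_{ji}(\Sigma Y)_{il}+2F_{ji}F_{il}(F\sigma F)_{jl},$$
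where $\sigma=\E xx^*$. The last term has $\ell^1$ norm $O(p_i/W)$. Extending the first two to $J\times J$ costs $O(|g_i|^2+p_i^2)$. Including the indices $i\in J_*$ in the average over $i$ costs $O(b/(mW))$. By Proposition \ref{row}(iv) again,
\begin{equation}\label{EY}
\Big\|\E(Y'-Y)-\frac2m(Y\Sigma Y-Y)\Big\|_{\ell^1}\ll\frac\omega m.
\end{equation}

Telescoping twice, we write $t'_l-t_l$ as $l\tr((\Sigma Y)^{l-1}\Sigma(Y'-Y))$ plus at most $l^2$ terms $\tr(U(Y'-Y)U'(Y'-Y))$, where $U,U'$ have bounded entries. For vectors $u,u'$ with bounded entries,
$$|u^{T}(F\circ\Delta_0)u'|\ll\|F\|\|\Delta_0\|_1\ll\|\Delta_0\|_1/W.$$
So by \eqref{Y}, each quadratic term has mean absolute value $O(\omega/m)$. In the linear term, $F\circ\Delta_0$ contributes $l\tr\Gamma\Delta_0$, where $\Gamma$ is independent of $x$ and $\|\Gamma\|_2\ll1$. This has second moment $O(l^2/(mW^2))$. With \eqref{Y} and \eqref{EY}, we obtain
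$$t'_l-t_l=\frac{2l}m(t_{l+1}-t_l)+X_l+\tilde X_l,$$
where $\E X_l=0$, $\E|X_l|^2\ll l^2\omega^2/m$ and $\E|\tilde X_l|\ll l^2\omega/m$.

Sum this over the window, whose ends are stopping times. By \eqref{omega},
$$\sum_s\frac{t_{l+1}-t_l}m=\frac{t_l({\rm end})-t_l({\rm start})}{2l}+\mathcal R_l,\qquad\E|\mathcal R_l|\ll lL\sqrt b\,e^{-\tau/2}.$$
Let $N:=\lceil e^{\tau/10}\rceil$. Since $L\le\tau^2$, Markov's inequality gives $\sum_{l\le N}|\mathcal R_l|\le1$ with probability $1-O(e^{-\tau/4})$. On this event, summation in $l$ and \eqref{sine} show that
$$\sum_s\frac{\Im t_1}m=\sum_s\frac{\Im t_l}m+O(1)\qquad(l\le N).$$
Average over $l\le N$ with weights proportional to $1/l$, and use \eqref{sine} once more. The left side is then $O(L/\log N+1)=O(\tau)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
Let $s_0$ be the first time that $\min(W_1,W_2)\le b'$. For $a=1,2$, let $s_a$ be the first time from $s_0$ on that $W_a\le2e^\tau b'$. Lemma \ref{single} bounds the contribution of $E_a$ from the steps $s\ge s_a$.

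By \eqref{clock}, we may assume that $\min(W_1,W_2)\le e^\tau b'$ from $s_0$ on. For $s_0\le s<s_a$ this excludes case (A) of Lemma \ref{close}, so (B) holds. By Lemma \ref{func} and \eqref{weights}, these steps and the steps $s<s_0$ contribute at most a constant times
$$\sum_a\sum_s1_{W_a\ge b'}\,h(W_a)\varpi_a.$$

The function $\phi(W):=\sqrt W/(\sqrt W+\sqrt{b'})$ is increasing, concave and bounded, and $W\phi'(W)\gg h(W)$ for $W\ge b'$. By \eqref{decay}, each summand is bounded by a constant times the expected decrease of $\phi(W_a)$. So after any stopping time, the remainder of the sum has conditional expectation $O(1)$. The summands are also $O(1)$. Repeated use of Markov's inequality shows that the sum exceeds $\tau$ with probability $O(e^{-c\tau})$.
\end{proof}

This completes the proof of Theorem \ref{phase}, and hence of Theorem \ref{main}.

\section{Lower bounds}\label{lower}

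We prove Proposition \ref{sharp} by giving one example for each term. Both are Wigner matrices with $I=(-\infty,0]$, so that $\mu(I)=n/2$.

For the second term, take $n=\lceil2T\rceil$, with random signs off the diagonal. Let the diagonal entries be symmetric, with $\P(|\xi_{ii}|>t)$ equal to $(1+t)^{-5}$ or to $e^{-t^\alpha}$. The off-diagonal part has norm at most $C\sqrt n$ with probability at least $1/2$. Independently, all diagonal entries exceed $C\sqrt n$ with probability $\exp(-O(T\psi(T)))$. If both events occur, then $N_I=0$.

For the first term, take the GUE with $n=\lfloor k\rfloor$. The rate in this example was computed in the physics literature \cite{MNSV}; we give a short proof of the bound we need. The eigenvalues $x_j$ of $M_n/\sqrt n$ have density proportional to $e^{-\mathcal H}$, where
$$\mathcal H=\frac n2\sum_jx_j^2-\sum_{j\ne l}\log|x_j-x_l|.$$
Their one-point function is $O(n)$. As the process is determinantal, the two-point function is $O(n^2)$.

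Let $a:=CT/n$ with $C$ large; this is small if $c$ is small. Put
$$\ell:=\log a^{-2},\qquad u(x):=\frac1\ell\log\frac{1+x^2}{a^2+x^2}.$$
Then $|2au'|\le1/2$ and $u(a)\ge1/2$. Let $\P_\pm$ be the law of the points $x_j\pm2au(x_j)$. By a change of variables, its relative entropy with respect to $\P$ is the expected change of $\mathcal H$ minus $\E\sum_j\log(1\pm2au'(x_j))$. Both entropies are nonnegative, and the terms of first order cancel in their sum. So each is at most a constant times
$$a^2\left(n^2\int u^2+n\int u'^2+n^2\iint\Big(\frac{u(x)-u(y)}{x-y}\Big)^2dx\,dy\right).$$
The Fourier transform of $u$ is a constant multiple of $(e^{-a|t|}-e^{-|t|})/(\ell|t|)$. Thus the three integrals are $O(\ell^{-2})$, $O(a^{-1}\ell^{-2})$ and $O(\ell^{-1})$, and the entropies are $O(T^2/\ell)$.

By Theorem \ref{main}, with probability at least $1/2$ there are at least $n/2+T$ points $x_j\le a$. The map $x\mapsto x-2au(x)$ sends these points into $I$. So the event $\{N_I\ge n/2+T\}$ has $\P_-$-probability at least $1/2$. By the entropy inequality, its $\P$-probability is $\gg\exp(-O(T^2/\ell))$. Since $\ell\asymp\log(2+k/T)$, this proves Proposition \ref{sharp}.

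\end{document}
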